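\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\En}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dd}{\mathbf{d}}
\DeclareMathOperator{\md}{mid}
\DeclareMathOperator{\br}{bar}
\DeclareMathOperator{\tr}{tr}

\title[Small cancellation and fixed points]{Small-cancellation groups with fixed points on all CAT(0) complexes}
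\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finite graphical presentations, with pieces of length at most $2$ and relators of arbitrarily large girth, whose groups fix a point in every isometric action on a piecewise Euclidean or piecewise hyperbolic CAT(0) complex with finitely many shapes. The dimension and the links of the complex are unrestricted. The same groups have fixed points on all Hadamard manifolds, all complete Euclidean buildings, and all complete CAT(0) spaces of dimension at most $2$.

This gives negative answers to both of Arenas's problems on CAT(0) and CAT($-1$) structures for cubical presentations. It also yields, for every $k\geq 6$, a $k$-systolic group that acts properly on no CAT(0) complex.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about whether sufficiently strong small cancellation forces non-positive curvature in the metric sense. A cubical presentation $X^*=\langle X\mid\{Y_i\}\rangle$ consists of a non-positively curved cube complex $X$ and local isometries $Y_i\to X$, and its group $\pi_1X^*$ is obtained by coning off the $Y_i$ \cite{Wise21}. Arenas \cite{Arenas} proved that the \emph{reduced space} $\bar X^*$, a quotient of the universal cover of the coned-off space, is contractible under the $C(9)$ condition. In \cite[Problems 8.1 and 8.2]{Arenas} she asked whether there is a geometric reason for this. For large $N$, does the $C'(\frac1N)$ condition, or at least the uniform $C''(\frac1N)$ condition, give $\bar X^*$ a CAT(0) structure? Does it give a CAT($-1$) structure when $\widetilde X$ is CAT($-1$)?

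There is a good deal of evidence in favour. Finitely presented classical $C'(\frac16)$ groups act geometrically on CAT(0) cube complexes \cite{Wise04}. In the uniform case, a folding construction of Gromov is used to obtain CAT($-1$) complexes \cite{Gromov01,Martin17,Brown16}. Simply connected graphical $C(3)$--$T(6)$ complexes admit CAT(0) metrics after simplification \cite{Gui26}.

We show that the answer is no, already when $X$ is a bouquet of circles. Moreover, folding, cubulating, or otherwise replacing $\bar X^*$ by another polyhedron cannot help, because the obstruction lies in the group. By a \emph{CAT(0) complex} we mean a piecewise Euclidean or piecewise hyperbolic complex with finitely many isometry types of cells whose path metric is CAT(0). It need not be locally finite.

\begin{theorem}[Theorem~\ref{thm:main} and Proposition~\ref{prop:examples}]\label{thm:intro}
For every $\gamma\geq 13$ there is a finite cubical presentation $X^*=\langle X\mid\{Y_i\}\rangle$ in which $X$ is a bouquet of circles, each $Y_i$ is a finite graph of girth at least $\gamma$, and every piece has length at most $2$, with the following property. The infinite torsion-free hyperbolic group $\pi_1X^*$ fixes a point whenever it acts by isometries on
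\begin{enumerate}
\item a CAT(0) complex of any dimension,
\item a Hilbert space, a Hadamard manifold, or a complete Euclidean building,
\item a complete CAT(0) space of dimension at most $2$, or
\item a closed convex subset of a finite product of such spaces.
\end{enumerate}
\end{theorem}

The bound on pieces is optimal: if pieces have length at most $1$ and the girth is at least $6$, then $\bar X^*$ is a CAT(0) complex (Subsection~\ref{subsec:sharp}).

Theorem~\ref{thm:intro} rests on a Poincar\'e inequality for sparse abelian Cayley graphs, whose constant does not depend on the target:

\begin{theorem}[Theorem~\ref{thm:discrete}]\label{thm:introPI}
For every $M\geq2$ and all sufficiently large $n$, there is a probability measure $\mu$ on $\Omega=(\Z/M)^n$, supported on at most $5^n$ elements, such that every map $f$ from $\Omega$ to a CAT(0) polyhedral cone satisfies
\[
\E d(f(y),f(y'))^2\leq 144\ \E d(f(y),f(y+s))^2 .
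\]
Here $y,y',s$ are independent, $y$ and $y'$ are uniform in $\Omega$, and $s$ has law $\mu$.
\end{theorem}

\subsection{Applications}
Since a tree is CAT($-1$), the first corollary answers all the questions above.

\begin{corollary}[Corollary~\ref{cor:arenas}]
For every $N$ there is a compact cubical presentation satisfying the uniform $C''(\frac1N)$ condition, with $\widetilde X$ a tree, such that $\bar X^*$ has no $\pi_1X^*$-invariant CAT(0) metric. No finite-index subgroup of $\pi_1X^*$ acts properly on a CAT(0) complex.
\end{corollary}

Januszkiewicz and \'Swi\k{a}tkowski \cite{JS06} showed that a $k$-systolic complex is CAT(0) once $k$ is large in terms of its dimension. The dependence on the dimension cannot be removed, even if one is allowed to change the complex and keep only the group:

\begin{corollary}[Corollary~\ref{cor:systolic}]
For every $k\geq6$ there is an infinite $k$-systolic hyperbolic group that fixes a point in every isometric action on a CAT(0) complex.
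\end{corollary}

\subsection{Theorem~\ref{thm:intro} and earlier fixed-point theorems}
The idea of forcing fixed points with graphical relators is Gromov's \cite{Gromov03}. It gives graphical small-cancellation groups with property (T) \cite{Silberman03,OW07}. Izeki, Kondo and Nayatani \cite{IKN12} and Naor and Silberman \cite{NS11} extended it to classes of CAT(0) spaces with uniformly mild singularities, such as those whose Izeki--Nayatani invariant \cite{IN05} is bounded away from $1$. These arguments require the \emph{relators} to satisfy a Poincar\'e inequality with values in the target. They do not reach all CAT(0) complexes, since the cone over a suitably scaled graph of large girth is itself CAT(0) \cite{Gromov03,Kondo12}. Such cones are exactly what one would use to build a CAT(0) structure on $\bar X^*$.

We place the expansion in the \emph{alphabet} instead. The only metric property of the relators used in the fixed-point argument is a bound on their diameter.

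In another direction, Brady and Crisp \cite{BC07} found $2$-dimensional hyperbolic groups with no proper action on a proper $2$-dimensional CAT(0) space, and a hyperbolic group with no geometric action on any proper CAT(0) space is constructed in \cite{OAI26}. The latter result allows more general spaces than ours, but concerns only geometric actions. It uses heavily overlapping relations of lengths $4$ and $6$, and so does not address small cancellation.

\subsection{Strategy and structure}
Suppose that a group acts on a CAT(0) space, and that $z$ is the barycentre of its translates by the generators. If a relator contained all the generators at each of its vertices, the maximum principle would force its image to be a point. Small cancellation only allows it to contain very few. We therefore look for small subsets of the alphabet that stay nearly balanced whenever the whole alphabet is balanced.

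Section~\ref{sec:back} contains background. In Section~\ref{sec:torus} we prove a Poincar\'e inequality on high-dimensional tori, by an argument in the spirit of the Bochner method for harmonic maps into complexes \cite{GS92}. In Section~\ref{sec:sample} we discretise it and extract the required subsets. We build the presentation in Section~\ref{sec:build} and prove the fixed-point theorem in Section~\ref{sec:fixed}. The corollaries are in Section~\ref{sec:app}, and Section~\ref{sec:final} discusses sharpness and what remains open.

\section{Background}\label{sec:back}

\subsection{Small-cancellation notions}\label{subsec:sc}
We only need $1$-dimensional cubical presentations. Let $X$ be a finite bouquet of circles, and let $Y_i\to X$ be finitely many immersions of finite connected graphs without vertices of degree less than $2$. Thus the oriented edges of the $Y_i$ are labelled by letters, and the edges leaving any vertex have distinct labels. The $2$-complex $X^*$ is obtained by attaching a cone on each $Y_i$ to $X$.

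A \emph{piece} is a word that is read along two distinct immersed paths in $\bigsqcup Y_i$. Every cone-piece in the sense of \cite{Wise21,Arenas} is such a word, and in dimension $1$ the wall-pieces are single vertices. The \emph{uniform $C''(\frac1N)$ condition} holds if every piece is shorter than $\frac1N$ times the least girth of the $Y_i$. It implies $C'(\frac1N)$ and $C(N)$.

An element of $\pi_1X$ that stabilises $\widetilde Y_i$ without lying in $\pi_1Y_i$ produces arbitrarily long pieces. So when pieces are bounded, $\bar X^*$ is simply the universal cover of $X^*$.

\begin{theorem}[{Gromov; see \cite[Theorem 1]{Ollivier06}}]\label{thm:ollivier}
If the uniform $C''(\frac16)$ condition holds, then $\pi_1X^*$ is torsion-free and hyperbolic, and its shortest relation has length equal to the least girth of the $Y_i$. In particular, $\pi_1X^*$ is infinite.
\end{theorem}

\subsection{Hadamard spaces}
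A \emph{Hadamard space} $H$ is a complete CAT(0) space. The following facts can be found in \cite{BH99,Sturm03,Bacak14}. Midpoints satisfy
\begin{gather}
d(w,\md(a,b))^2\leq \tfrac12d(w,a)^2+\tfrac12d(w,b)^2-\tfrac14d(a,b)^2,\label{eq:CN}\\
d(\md(a,b),\md(a',b'))\leq\tfrac12 d(a,a')+\tfrac12 d(b,b').\label{eq:mid}
\end{gather}
A decreasing sequence of non-empty bounded closed convex sets has non-empty intersection. Hence a lower semicontinuous convex function with bounded sublevel sets attains its infimum.

A square-integrable random point $P$ has a \emph{barycentre} $b=\br P$, the unique minimiser of $\E d(\cdot,P)^2$. It satisfies the \emph{variance inequality}
\begin{equation}\label{eq:var}
\E d(w,P)^2\geq d(w,b)^2+\E d(b,P)^2\qquad(w\in H).
\end{equation}
We also have $d(\br P,\br P')\leq\E d(P,P')$, and Jensen's inequality $\varphi(\br P)\leq\E\varphi(P)$ for Lipschitz convex $\varphi$. The square-integrable maps with separable range from a probability space to $H$ form a Hadamard space, in which midpoints are taken pointwise.

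A \emph{Hadamard cone} is a Euclidean cone that is a Hadamard space. We write $|v|$ for the distance from $v$ to the apex, and $\langle v,w\rangle=\frac12(|v|^2+|w|^2-d(v,w)^2)$. The function $\langle\cdot,w\rangle$ is $-|w|$ times a Busemann function, so it is concave and $|w|$-Lipschitz. A random point $P$ of a Hadamard cone is \emph{centred} if $\E\langle P,w\rangle\leq0$ for all $w$.

The completed tangent cone $T_aH$ is a Hadamard cone. The map $\log_a\colon H\to T_aH$ is $1$-Lipschitz, and $|\log_ap|=d(a,p)$. By the first variation formula, $\log_bP$ is centred when $b=\br P$.

\subsection{Polyhedral cones}\label{subsec:cones}
A \emph{polyhedral cone} is a Hadamard cone $C$ over a piecewise spherical simplicial complex with finitely many isometry types of simplices. Its \emph{cells} are the apex and the open cones over open simplices. They partition $C$, and we identify each cell $\sigma$ isometrically with an open convex subset of some $\R^m$. Each $m$-cell is open in the union of all $m$-cells, so a separable subset of $C$ meets only countably many cells.

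For $a\in\sigma$, the cone $T_aC$ splits as the product of $\R^m$ and another cone \cite[Chapter I.7]{BH99}. For $p\in C$, let $-\xi(a,p)$ be the $\R^m$-component of $\log_ap$. By the first variation formula, the restriction of $d(\cdot,p)^2$ to $\sigma$ is differentiable at $a$, with gradient $2\xi(a,p)$. Since $\log_a$ is $1$-Lipschitz,
\begin{gather}
d(q,p)^2\geq d(a,p)^2+2\langle\xi(a,p),q-a\rangle+|q-a|^2\qquad(q\in\sigma),\label{eq:xi1}\\
|\xi(a,p)|\leq d(a,p),\qquad|\xi(a,p)-\xi(a,p')|\leq d(p,p').\label{eq:xi2}
\end{gather}

\begin{definition}
A Hadamard cone is \emph{finitely polyhedral} if each of its finite subsets embeds isometrically in some polyhedral cone. A Hadamard space is \emph{infinitesimally polyhedral} if all its tangent cones are finitely polyhedral.
\end{definition}

\subsection{Second derivatives}
Let $\T=\R^n/\Z^n$. The next lemma is a classical result of Calder\'on--Zygmund type. We recall how it follows from the first-order case.

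\begin{lemma}\label{lem:CZ}
Suppose that the distributional second derivatives of $u\in L^1(\T)$ are finite measures. Let $\nabla^2u(x)[v]$ be the density of the absolutely continuous part of $\partial_v^2u$, a quadratic form in $v\in\R^n$. Then $u\in W^{1,1}$, and for almost every $x$,
\[
t^{-2}\big(u(x+tv)-u(x)-t\,\partial_vu(x)-\tfrac12t^2\,\nabla^2u(x)[v]\big)\longrightarrow0\quad\text{in }L^1_{loc}(dv)\text{ as }t\to0.
\]
\end{lemma}

\begin{proof}
The gradient of $u$ is a function of bounded variation. By \cite[Theorem 3.83]{AFP}, it is differentiable in the $L^1$ sense almost everywhere, and its differential is the density of the absolutely continuous part of its derivative. Let $x$ be such a point that is also a Lebesgue point of $u$, and let $h$ be $u$ minus the proposed Taylor polynomial. The mean of $|\nabla h|$ on $B(x,t)$ is $o(t)$. Let $h_t$ be the mean of $h$ on this ball. By the Poincar\'e inequality, the mean of $|h-h_t|$ on it is $o(t^2)$, so $h_t-h_{t/2}=o(t^2)$. Since $h_t\to0$, summing over dyadic scales gives $h_t=o(t^2)$.
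\end{proof}

\section{Smoothing maps from a torus}\label{sec:torus}

Throughout this section $n\geq2$, $C$ is a polyhedral cone, and $\HH=L^2(\T;C)$, with metric $\dd$. For $f\in\HH$ and $v\in\R^n$, put $f^v(x)=f(x+v)$. This is a continuous isometric action on $\HH$. For a map $f$ defined on any probability space, put
\[
D(f)=\iint d(f(x),f(x'))^2\,dx\,dx'.
\]

We use two kinds of random translation. The first is $G=\sqrt\tau Z$, where $Z$ is a standard Gaussian vector in $\R^n$ and $\tau$ is an independent exponential variable of mean $1$. The law of $G$ is symmetric and equivalent to Lebesgue measure. Its covariance is the identity, and its characteristic function is $(1+|\zeta|^2/2)^{-1}$.

For the second, fix a random vector $V\in\{\pm1\}^n$ with unbiased, $4$-wise independent coordinates that takes at most $(2n)^4$ values. For instance, take a field of characteristic $2$ and order between $n$ and $2n$, evaluate a uniformly random polynomial of degree at most $3$ at $n$ distinct points, and apply a non-trivial additive character. Let $\Pi=(V_1,\dots,V_k)$ consist of independent copies of $V$, and put
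\[
U_k=t_1V_1+\dots+t_kV_k,
\]
where the $t_i$ are independent and uniform in $[0,1]$. Given $\Pi$, the image of $U_k$ in $\T$ is uniform in a subtorus $\T_\Pi$ of dimension at most $k$.

\begin{theorem}\label{thm:torus}
Let $j\geq1$ be an integer and let $k=100j^2$. Every $f\in\HH$ satisfies
\[
D(f)\leq72\ \E\dd(f,f^{U_k})^2+32\ \E\dd(f,f^{2^{-j}G})^2 .
\]
\end{theorem}

The idea is to replace $f$ by a smoothing $g$ that has a Hessian with values in a Euclidean space. The Laplacian of $g$ along $\T_\Pi$ is then close to its full Laplacian, after normalisation, although $\Pi$ takes very few values.

\subsection{Energy and second differences}
Let $\mathcal S=\{1,\frac14,\frac1{16},\dots\}$. Define
\[
R_s(f)=\E\dd(f,f^{\sqrt sG})^2,\qquad\En(f)=\sup_{s\in\mathcal S}R_s(f)/s\in[0,\infty].
\]
The triangle inequality gives $R_{4s}\leq4R_s$, so $R_s/s$ increases to $\En$ as $s$ decreases in $\mathcal S$. Each $R_s$ is continuous and convex. Thus $\En$, a version of the Korevaar--Schoen energy \cite{KS93}, is lower semicontinuous and convex. It is translation invariant and vanishes on constant maps.

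The following lemma is a form of the metric Markov cotype inequality of Ball \cite{Ball92} and Mendel--Naor \cite{MN13}. It matters that the coefficient of $s\En$ is exactly $1$.

\begin{lemma}\label{lem:cotype}
For every $f\in\HH$ and $s\in\mathcal S$ there is $y\in\HH$ with $2\dd(y,f)^2+s\En(y)\leq R_s(f)$.
\end{lemma}

\begin{proof}
Let $h\in\mathcal S$ with $h<s$, and put $\lambda=s/h-1$. Let $B$ have the law of $\sqrt hG$. Let $W$ be independent of $B$, equal to $0$ with probability $1/(1+\lambda)$, and distributed as $\sqrt sG$ otherwise. The characteristic function of $W$ is $(1+h|\zeta|^2/2)/(1+s|\zeta|^2/2)$, so $W-B$ has the law of $\sqrt sG$.

Send $y\in\HH$ to the barycentre of the random point that equals $f$ with probability $1/(1+\lambda)$ and $y^B$ otherwise. This map is $\frac{\lambda}{1+\lambda}$-Lipschitz, so it has a fixed point $y$. Apply \eqref{eq:var} with $w=f^W$ and average over $W$:
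\[
\E\dd(f^W,f)^2+\lambda\,\E\dd(f^W,y^B)^2\geq(1+\lambda)\,\E\dd(f^W,y)^2+\dd(y,f)^2+\lambda R_h(y).
\]
Put $\beta=\E\dd(f^{\sqrt sG},y)^2$. The left side is at most $R_s(f)+\lambda\beta$, and the first term on the right equals $\dd(f,y)^2+\lambda\beta$. Therefore
\[
2\dd(y,f)^2+(s-h)R_h(y)/h\leq R_s(f).
\]
The solutions $y$ of this inequality form a non-empty bounded closed convex set, which shrinks as $h$ decreases. Any point in the intersection of these sets will do.
\end{proof}

Now fix $T>0$ and a random point $P$ of $\HH$ with finitely many values, independent of $G$. Let $g$ minimise
\[
\Phi_T(y)=2\,\E\dd(y,P)^2+T\En(y),
\]
and put $\delta^2=\E\dd(g,P)^2$. For $t\in\{\frac12,\frac14,\frac18,\dots\}$, consider the second difference
\[
m_t(x,v)=t^{-2}\,d\big(g(x),\md(g(x+tv),g(x-tv))\big).
\]

\begin{lemma}\label{lem:second}
For every such $t$ we have $\E\int_\T m_t(x,G)^2\,dx\leq8\delta^2/T^2$.
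\end{lemma}

\begin{proof}
Let $y\in\HH$ and $r=\dd(y,g)$. Strong convexity of the squared distance gives $\Phi_T(y)\geq\Phi_T(g)+2r^2$. Since $\E\dd(y,P)^2\leq(\delta+r)^2$, it follows that $\En(y)\geq\En(g)-4\delta r/T$. Lemma~\ref{lem:cotype}, applied to $g$, now gives
\[
R_s(g)\geq\min_{r}\big(2r^2+s\En(g)-4s\delta r/T\big)=s\En(g)-2s^2\delta^2/T^2\qquad(s\in\mathcal S).
\]
Also $R_s(g)\leq s\En(g)<\infty$. Hence, by \eqref{eq:CN},
\[
\E\dd\big(g,\md(g^{tG},g^{-tG})\big)^2\leq R_{t^2}(g)-\tfrac14R_{4t^2}(g)\leq8t^4\delta^2/T^2.\qedhere
\]
\end{proof}

\subsection{A Euclidean Hessian}
So far $C$ could have been any Hadamard space. We now use its cells.

\begin{lemma}\label{lem:hessian}
For almost every $x\in\T$ the following holds, where $\sigma\subset\R^m$ is the cell containing $g(x)$. There are a linear map $L_x\colon\R^n\to\R^m$ and a homogeneous quadratic map $A_x\colon\R^n\to\R^m$, measurable in $x$, such that
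\begin{equation}\label{eq:taylor}
t^{-2}\,d\big(g(x+tv),\ g(x)+tL_xv+\tfrac12t^2A_x(v)\big)\longrightarrow0
\end{equation}
locally in measure in $v$, as $t\to0$. Moreover:
\begin{enumerate}
\item\label{it:A} $\E\int|A_x(Z)|^2\,dx\leq16\delta^2/T^2$.
\item\label{it:convex} For all $p\in C$ and $v\in\R^n$, the function $h_{p,v}(x)=|L_xv|^2+\langle\xi(g(x),p),A_x(v)\rangle$ is integrable, and $\partial_v^2\,d(g,p)^2\geq2h_{p,v}$ as distributions.
\item\label{it:L} $\dd(g,g^v)^2\leq\int|L_xv|^2\,dx$ for all $v\in\R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in C$, let $u_p=d(g,p)^2\in L^1(\T)$. By convexity of $d(\cdot,p)^2$,
\[
u_p(x+tv)+u_p(x-tv)-2u_p(x)\geq-4t^2\,d(g(x),p)\,m_t(x,v).
\]
By Lemma~\ref{lem:second} and Fatou's lemma, for almost every $v$ some subsequence of $m_t(\cdot,v)$ converges weakly in $L^2(\T)$. For these $v$, the distribution $\partial_v^2u_p$ is bounded below by an $L^1$ function, so it is a finite measure with non-negative singular part. Since $\partial_v^2u_p$ is quadratic in $v$, all second derivatives of $u_p$ are finite measures. By continuity in $v$, the singular part of $\partial_v^2u_p$ is non-negative for \emph{every} $v$.

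The range of $g$ meets countably many cells. On such a cell $\sigma$, each coordinate of $\R^m$ is a constant plus a linear combination of functions $d(\cdot,p)^2$ with $p\in\sigma$. So on $g^{-1}(\sigma)$, the map $g$ agrees with a map $w\colon\T\to\R^m$ whose coordinates satisfy the hypothesis of Lemma~\ref{lem:CZ}. Almost every $x\in g^{-1}(\sigma)$ is a density point of $g^{-1}(\sigma)$ at which $w$ has a second-order expansion. The coefficients of this expansion give $L_x$ and $A_x$, and \eqref{eq:taylor} follows.

By \eqref{eq:mid} and \eqref{eq:taylor},
\begin{equation}\label{eq:midtaylor}
t^{-2}\,d\big(\md(g(x+tv),g(x-tv)),\ g(x)+\tfrac12t^2A_x(v)\big)\longrightarrow0
\end{equation}
locally in measure in $v$. Thus $m_t(x,G)\to\frac12|A_x(G)|$ in probability, where $x$ is uniform in $\T$. Fatou's lemma gives $\E\int|A_x(G)|^2dx\leq32\delta^2/T^2$. This is \eqref{it:A}, because $\E\tau^2=2$.

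Fix $p$, and let $x$ be a point at which both \eqref{eq:taylor} and the expansion of $u_p$ hold. Apply \eqref{eq:xi1} with $a=g(x)$ and $q=g(x)\pm tL_xv+\frac12t^2A_x(v)$, add the two inequalities, divide by $t^2$, and let $t\to0$. This gives
\[
\nabla^2u_p(x)[v]\geq2h_{p,v}(x)
\]
for almost every $v$, and hence for every $v$. The left side is integrable in $x$. So is $\langle\xi(g(x),p),A_x(v)\rangle$, by \eqref{eq:xi2} and \eqref{it:A}. Therefore $|L_xv|^2$ is integrable too. As the singular part of $\partial_v^2u_p$ is non-negative, \eqref{it:convex} follows.

Comparing first-order terms gives $\partial_vu_p(x)=2\langle\xi(g(x),p),L_xv\rangle$. Hence $|\partial_v\sqrt{u_p+\epsilon}|\leq|L_xv|$ almost everywhere, for every $\epsilon>0$. Integrating along lines and letting $\epsilon\to0$, we get
\[
|d(g(x+v),p)-d(g(x),p)|\leq\int_0^1|L_{x+tv}v|\,dt
\]
for almost every $x$. Taking the supremum over $p$ in a countable dense subset of the range of $g$ replaces the left side by $d(g(x+v),g(x))$. Squaring and integrating gives \eqref{it:L}.
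\end{proof}

Write $\tr A_x=\sum_iA_x(e_i)$ and $|L_x|^2=\sum_i|L_xe_i|^2$, where $(e_i)$ is the standard basis. For $y\in\HH$, write $\xi_y(x)=\xi(g(x),y(x))$. The minimality of $g$ controls the direction of its Laplacian:

\begin{lemma}\label{lem:sign}
$\E\int\langle\xi_P(x),\tr A_x\rangle\,dx\geq0$.
\end{lemma}

\begin{proof}
Let $y_t=\md(g^{tG},g^{-tG})$. By convexity and translation invariance, $\En(y_t)\leq\En(g)$. Since $g$ minimises $\Phi_T$, the quantity
\[
Q_t=t^{-2}\big(d(y_t(x),P(x))^2-d(g(x),P(x))^2\big)
\]
has non-negative mean over $x$, $G$ and $P$. By \eqref{eq:midtaylor} and the differentiability of $d(\cdot,P(x))^2$ along cells, $Q_t\to\langle\xi_P(x),A_x(G)\rangle$ in probability. Moreover,
\[
|Q_t|\leq2\,d(g(x),P(x))\,m_t(x,G)+t^2m_t(x,G)^2 .
\]
By Lemma~\ref{lem:second}, the first term is a fixed $L^2$ function times an $L^2$-bounded sequence, and the second tends to $0$ in $L^1$. So the $Q_t$ are uniformly integrable, and their limit has non-negative mean. Finally, $\E A_x(G)=\tr A_x$.
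\end{proof}

\subsection{From small scales to large scales}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Put $\ell^2=\E\dd(f,f^{U_k})^2$. Let $P=P_\Pi$ be the barycentre of $f^{U_k}$ conditional on $\Pi$. Then $P_\Pi$ is $\T_\Pi$-invariant, and $\E\dd(f,P)^2\leq\ell^2$ by \eqref{eq:var}. Let $K(T)=\min\Phi_T$, and keep the notation $g,\delta,L,A$ for the minimiser at a given $T$. Note that $2\delta^2\leq K(T)$.

We first claim that for every $\Pi$ and every $v\in\{V_1,\dots,V_k\}$,
\begin{equation}\label{eq:circle}
\int|L_xv|^2+\langle\xi_{P_\Pi}(x),A_x(v)\rangle\,dx\leq0 .
\end{equation}
If $\chi\geq0$ is smooth and $\T_\Pi$-invariant, then $\partial_v^2\chi=0$, so Lemma~\ref{lem:hessian}\eqref{it:convex} gives $\int\chi h_{p,v}\leq0$ for every $p\in C$. By mollification, the same holds when $\chi$ is the indicator of an invariant measurable set. Summing proves \eqref{eq:circle} with $P_\Pi$ replaced by any invariant map with finitely many values. Such maps approximate $P_\Pi$ in $\HH$, and the claim follows from \eqref{eq:xi2}.

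Let $A_{x,\Pi}=\frac1k\sum_iA_x(V_i)$, and write $A_x(v)=\sum a_{il}v_iv_l$ with $a_{il}=a_{li}$. By $4$-wise independence, $A_x(V)$ has mean $\tr A_x$ and variance $2\sum_{i\neq l}|a_{il}|^2\leq\E|A_x(Z)|^2$. So Lemma~\ref{lem:hessian}\eqref{it:A} gives
\[
\E\int|A_{x,\Pi}-\tr A_x|^2\,dx\leq\frac{16\delta^2}{kT^2}.
\]
Average \eqref{eq:circle} over $v$ and $\Pi$, and then use Lemma~\ref{lem:sign}, \eqref{eq:xi2} and Cauchy--Schwarz:
\begin{equation}\label{eq:bochner}
\int|L_x|^2\leq-\E\int\langle\xi_P,A_{x,\Pi}\rangle\leq-\E\int\langle\xi_P,A_{x,\Pi}-\tr A_x\rangle\leq\frac{4\delta^2}{T\sqrt k}\leq\frac{2K(T)}{T\sqrt k}.
\end{equation}

By Lemma~\ref{lem:hessian}\eqref{it:L}, $\En(g)\leq\int|L_x|^2$. Using $g$ as a competitor for $\Phi_{4T}$, we obtain
\[
K(4T)\leq K(T)+3T\En(g)\leq\big(1+6/\sqrt k\big)K(T).
\]
This holds for every $T>0$. As $\sqrt k=10j$, it follows that $K(1)\leq e^{3/5}K(4^{-j})\leq2K(4^{-j})$. Next, $2\,\E\dd(y,P)^2\leq4\dd(y,f)^2+4\ell^2$ for all $y$, so Lemma~\ref{lem:cotype} gives $K(4^{-j})\leq2R_{4^{-j}}(f)+4\ell^2$. Thus
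\[
K(1)\leq4R_{4^{-j}}(f)+8\ell^2 .
\]

Finally, take $T=1$. Averaging Lemma~\ref{lem:hessian}\eqref{it:L} over $v\in[-\frac12,\frac12]^n$ and using \eqref{eq:bochner} gives $D(g)\leq\frac1{12}\int|L_x|^2\leq K(1)/6$. Since $\dd(f,g)\leq\ell+\delta$,
\[
\sqrt{D(f)}\leq\sqrt{D(g)}+2\ell+2\delta\leq2\ell+2\sqrt{K(1)} .
\]
Therefore $D(f)\leq8\ell^2+8K(1)\leq72\ell^2+32R_{4^{-j}}(f)$.
\end{proof}

\section{Sampling in cones}\label{sec:sample}

From now on $\Omega=(\Z/M)^n$, and $y$ denotes a uniformly random element of $\Omega$ when it appears under an expectation.

\begin{theorem}\label{thm:discrete}
For every $M\geq2$ there is $n_0(M)$ with the following property. For $n\geq n_0(M)$ there is a probability measure $\mu$ on $\Omega$, supported on at most $5^n$ elements, such that every map $f$ from $\Omega$ to a finitely polyhedral cone satisfies
\[
D(f)\leq144\ \E d(f(y),f(y+s))^2,\qquad s\sim\mu .
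\]
\end{theorem}

\begin{proof}
The inequality involves finitely many points, so we may assume that the cone is polyhedral. Let $j$ be least with $2^j\geq256nM$, and let $k=100j^2$. Extend $f$ to $\T$ by $\hat f(x)=f(\lfloor Mx\rfloor)$, taking integer parts coordinatewise. Then $D(\hat f)=D(f)$. If $\theta$ is uniform in $[0,1)^n$, then
\[
\dd(\hat f,\hat f^v)^2=\E d\big(f(y),f(y+\lfloor\theta+Mv\rfloor)\big)^2 .
\]
For any fixed $s$ we have $\E d(f(y),f(y+s))^2\leq4D(f)$, by the triangle inequality through an independent uniform point. The probability that $\lfloor\theta+2^{-j}MG\rfloor\neq0$ is at most $2^{-j}nM\leq\frac1{256}$. So the last term in Theorem~\ref{thm:torus} is at most $D(f)/2$. The desired inequality follows, with $\mu$ the law of $\lfloor\theta+MU_k\rfloor$ modulo $M$.

It remains to count the support. There are at most $(2n)^{4k}$ values of $\Pi$. Round each $t_i$ down to a multiple of $1/(kM)$. There are $(kM)^k$ outcomes, and the rounding moves each coordinate of $MU_k$ by less than $1$. Given $\Pi$ and the rounded values, each coordinate of $\lfloor\theta+MU_k\rfloor$ takes at most $4$ values. So the support has at most $\big((2n)^4kM\big)^k4^n$ elements. For fixed $M$ we have $k=O(\log^2n)$, so this is at most $5^n$ for large $n$.
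\end{proof}

We now pass to a longer random walk, as in the nonlinear spectral calculus of \cite{MN13}. For a map $f$ from $\Omega$ to a Hadamard cone, put $\|f\|^2=\E|f(y)|^2$, and call $f$ \emph{centred} if the random point $f(y)$ is centred. The key feature of the next statement is that $r$ does not depend on $M$.

\begin{proposition}\label{prop:sampler}
For every $\epsilon\in(0,1)$ there is an integer $r\geq1$ with the following property. For all $M\geq2$ and $n\geq n_0(M)$, there is a probability measure $\omega$ on $\Omega$, supported on at most $6^{rn}$ elements, such that
\[
\E\langle w(y),f(y+s)\rangle\leq\epsilon\,\|w\|\,\|f\|,\qquad s\sim\omega,
\]
whenever $w$ and $f$ are maps from $\Omega$ to a finitely polyhedral cone and $f$ is centred.
\end{proposition}

\begin{proof}
Choose $\lambda$ with $\sqrt{72/\lambda}\leq\epsilon/4$. Let $J$ be geometric, with $\mathbb P(J=i)=\lambda^i/(1+\lambda)^{i+1}$ for $i\geq0$. Choose $r$ such that $\eta=\mathbb P(J>r)\leq\epsilon/4$. Let $W$ be a sum of $J$ independent samples from $\mu$, and let $\omega$ be the law of $W$ conditional on $J\leq r$. Its support has at most $(5^n+1)^r\leq6^{rn}$ elements.

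Let $C$ be the target. We work in the Hadamard cone $L^2(\Omega;C)$, where $\langle w,f\rangle=\E\langle w(y),f(y)\rangle$ and $f^s(y)=f(y+s)$. As in Lemma~\ref{lem:cotype}, there is an $F$ that is the barycentre of the random point equal to $f$ with probability $1/(1+\lambda)$, and to $F^s$ with $s\sim\mu$ otherwise. Jensen's inequality gives
\[
(1+\lambda)\langle w,F\rangle\geq\langle w,f\rangle+\lambda\,\E\langle w,F^s\rangle .
\]
This also holds for the translates of $w$, so iterating yields
\begin{equation}\label{eq:jensen}
\E\langle w,f^W\rangle\leq\langle w,F\rangle\leq\|w\|\,\|F\| .
\end{equation}

We show that $F$ is small. Put $e^2=\E d(F(y),F(y+s))^2$, with $s\sim\mu$. The barycentre minimises the mean squared distance among its own positive multiples, so $(1+\lambda)\|F\|^2=\langle F,f\rangle+\lambda\,\E\langle F,F^s\rangle$. That is,
\[
\|F\|^2+\lambda e^2/2=\langle F,f\rangle .
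\]
Let $y'$ be an independent copy of $y$. Since $f$ is centred, $\E\langle F(y'),f(y)\rangle\leq0$. The Lipschitz property of the inner product and Theorem~\ref{thm:discrete} therefore give
\[
\langle F,f\rangle\leq\E\big[|f(y)|\,d(F(y),F(y'))\big]\leq\|f\|\sqrt{D(F)}\leq12\|f\|e .
\]
Hence $\|F\|^2\leq12\|f\|e-\lambda e^2/2\leq72\|f\|^2/\lambda$.

Finally, $\langle w,f^W\rangle\geq-\|w\|\|f\|$ always. So by \eqref{eq:jensen}, its mean conditional on $J\leq r$ is at most $\frac{\epsilon/4+\eta}{1-\eta}\|w\|\|f\|\leq\epsilon\|w\|\|f\|$.
\end{proof}

\section{Assembling the presentation}\label{sec:build}

All the relators will be copies of one graph, provided by an argument of Erd\H{o}s and Sachs \cite{ES63}.

\begin{lemma}\label{lem:cage}
For all $m\geq1$ and $\gamma\geq3$ there is a finite connected $2m$-regular graph of girth at least $\gamma$ and diameter at most $\gamma$.
\end{lemma}

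\begin{proof}
Free groups are residually finite, so finite $2m$-regular graphs of girth at least $\gamma$ exist. Take one with the fewest vertices. Suppose that two vertices $x,x'$ are at distance greater than $\gamma$. Delete them, and join the neighbours of $x$ to those of $x'$ by a perfect matching. The result is $2m$-regular. A cycle using exactly one new edge contains an old path of length at least $\gamma-1$. A cycle using two or more contains an old path between distinct endpoints of new edges, and such a path has length at least $\gamma-2$. So the girth is still at least $\gamma$, contradicting minimality.
\end{proof}

\begin{construction}\label{cons}
Fix an integer $\gamma\geq13$ and put $\epsilon=1/(4\gamma+4)$. Let $r$ be given by Proposition~\ref{prop:sampler}. Choose an even integer $M>2\cdot12^{r(4\gamma+8)}$, and then $n\geq n_0(M)$. Let $\omega$ be the resulting measure on $\Omega=(\Z/M)^n$, let $S$ be its support, and let $m=|S|$. Then $2m\leq12^{rn}$.

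\emph{The alphabet.} Fix $\iota\in\Omega$ of order $2$. Let $X$ be the bouquet of $|\Omega|/2$ circles whose oriented edges are the letters $a_y$, for $y\in\Omega$, with $a_y^{-1}=a_{y+\iota}$.

\emph{The graph.} Let $\Theta$ be given by Lemma~\ref{lem:cage}. It has at most $(2m)^{\gamma+1}$ vertices. By Petersen's theorem, its edges can be partitioned into $m$ spanning $2$-regular subgraphs. Index these by $S$ and orient their cycles. Each $s\in S$ then defines a permutation $v\mapsto vs$ of the vertices. The edges of $\Theta$ are the pairs $(v,s)$, running from the \emph{tail} $v$ to $vs$.

\emph{The offsets.} Let $Q=S\cup(S+\iota)$. Choose $c_v\in\Omega$ for each vertex $v$ so that
\begin{equation}\label{eq:sidon}
c_{v}-c_{v'}-c_{w}+c_{w'}\in Q-Q-Q+Q\ \Longrightarrow\ (v,w)=(v',w')\text{ or }(v,v')=(w,w').
\end{equation}
To see that this is possible, choose the $c_v$ independently and uniformly. For a quadruple violating the conclusion of \eqref{eq:sidon}, some offset appears in the sum with coefficient $\pm1$ or $\pm2$. So the sum takes any given value with probability at most $(2/M)^n$. Hence \eqref{eq:sidon} fails with probability at most $(2m)^{4\gamma+4}(2m)^4(2/M)^n<1$.

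\emph{The relators.} For $u\in\Omega$, let $Y_u$ be a copy of $\Theta$ in which the edge $(v,s)$ is labelled $a_{u+c_v+s}$. Put
\[
X^*=\langle X\mid\{Y_u\}_{u\in\Omega}\rangle,\qquad\Gamma=\pi_1X^* .
\]
\end{construction}

\begin{lemma}\label{lem:pieces}
Each $Y_u\to X$ is an immersion, and every piece has length at most $2$.
\end{lemma}

\begin{proof}
An edge of $Y_u$ with tail $v$, traversed in either direction, reads a letter with index in $u+c_v+Q$. Consider two distinct edges at a vertex of $Y_u$, both traversed away from it. If they have the same tail, then that tail is the common vertex, and their letters differ by construction. If they have distinct tails $v,v'$ and read the same letter, then $c_v-c_{v'}\in Q-Q$. This contradicts \eqref{eq:sidon} with $w=w'$. So $Y_u\to X$ is an immersion.

Now suppose that immersed paths $\alpha$ in $Y_u$ and $\alpha'$ in $Y_{u'}$, both of length $3$, read the same word. Let $v_1,v_2,v_3$ and $v_1',v_2',v_3'$ be the tails of their successive edges. Then $u-u'+c_{v_i}-c_{v_i'}\in Q-Q$ for each $i$. Subtracting and applying \eqref{eq:sidon}, we find that for all $i$ and $l$,
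\[
(v_i,v_l)=(v_i',v_l')\quad\text{or}\quad(v_i,v_i')=(v_l,v_l').
\]
The first and third edges of $\alpha$ are disjoint, so $v_1\neq v_3$. Hence $v_1=v_1'$ and $v_3=v_3'$. Taking $(i,l)=(1,2)$, either alternative now gives $v_2=v_2'$.

View both paths in $\Theta$. As the girth exceeds $6$, both traverse the unique geodesic from $v_1$ to $v_3$, and this geodesic contains both middle edges. Suppose that the middle edges differ. Then the geodesic has length $2$, and after possibly exchanging the paths, the first two edges of $\alpha$ are the last two edges of $\alpha'$. This gives $v_1=v_2'=v_2=v_3'=v_3$, a contradiction.

So the paths traverse the same middle edge in the same direction. Comparing its labels gives $u=u'$, and then $\alpha=\alpha'$ because $Y_u\to X$ is an immersion.
\end{proof}

\section{Fixed points}\label{sec:fixed}

We find fixed points by repeatedly decreasing the energy of an orbit, following the scheme of \cite{Wang00,Gromov03,IN05}.

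\begin{theorem}\label{thm:main}
The group $\Gamma$ of Construction~\ref{cons} is infinite, torsion-free and hyperbolic. Every isometric action of $\Gamma$ on an infinitesimally polyhedral Hadamard space has a global fixed point.
\end{theorem}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:pieces} and Theorem~\ref{thm:ollivier}, since $2<\gamma/6$.

Let $\Gamma$ act on such a space $H$, and let $z\in H$. Put
\[
e=e(z)=\big(\E d(z,a_yz)^2\big)^{1/2},\qquad b=\br(a_yz),\qquad\eta=d(z,b).
\]
The map $f\colon\Omega\to T_bH$ given by $f(y)=\log_b(a_yz)$ is centred. By \eqref{eq:var} and the triangle inequality,
\begin{equation}\label{eq:fnorm}
(e-\eta)^2\leq\|f\|^2\leq e^2-\eta^2 .
\end{equation}
In particular $\eta\leq e$. We claim that $\eta\geq\epsilon e$.

Fix a base vertex of $\Theta$. Let $\phi_u(v)\in\Gamma$ be the element read in $Y_u$ along any path from the base vertex to $v$, and put $p_{u,v}=\phi_u(v)^{-1}z$. Let $u$ and $v$ be independent and uniform, and define
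\[
\rho^2=\E d(z,p_{u,v})^2,\qquad R^2=\E d(b,p_{u,v})^2 .
\]
The label in $Y_u$ of any fixed edge of $\Theta$ is a uniformly random letter. Since $\Theta$ has diameter at most $\gamma$, Minkowski's inequality gives $\rho\leq\gamma e$. Also $|R-\rho|\leq\eta$. Hence
\begin{equation}\label{eq:radii}
R\leq(\gamma+1)e,\qquad\rho^2-R^2\leq2\gamma e\eta .
\end{equation}

Let $s\sim\omega$ be independent of $u$ and $v$. Then $(u,vs)$ has the same law as $(u,v)$. Moreover $\phi_u(vs)=\phi_u(v)a_{u+c_v+s}$, so $d(z,p_{u,vs})=d(a_{u+c_v+s}z,p_{u,v})$. As $\log_b$ is $1$-Lipschitz,
\[
\rho^2=\E d(a_{u+c_v+s}z,p_{u,v})^2\geq\|f\|^2+R^2-2\,\E\langle\log_bp_{u,v},f(u+c_v+s)\rangle .
\]
For each fixed $v$, apply Proposition~\ref{prop:sampler} to $w_v(y)=\log_bp_{y-c_v,v}$. Since the mean of $\|w_v\|^2$ is $R^2$, the last expectation is at most $\epsilon R\|f\|$. With \eqref{eq:fnorm} and \eqref{eq:radii}, this gives
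\[
e^2-2e\eta\leq\|f\|^2\leq2\gamma e\eta+2\epsilon(\gamma+1)e^2=2\gamma e\eta+e^2/2 .
\]
So $\eta\geq e/(4\gamma+4)=\epsilon e$, as claimed.

Let $z'=\md(z,b)$. By \eqref{eq:mid}, $d(z',a_yz')\leq\frac12d(b,a_yz)+\frac12d(b,a_y^{-1}z)$. The alphabet is closed under inversion, so
\[
e(z')\leq\|f\|\leq\sqrt{1-\epsilon^2}\ e(z),\qquad\text{while}\qquad d(z,z')\leq e(z).
\]
Iterating $z\mapsto z'$ produces a Cauchy sequence, whose limit is fixed by every $a_y$.
\end{proof}

\section{Some applications}\label{sec:app}

\subsection{Infinitesimally polyhedral spaces}
The \emph{dimension} of a Hadamard space is the supremum of the topological dimensions of its compact subsets. The next proposition completes the proof of Theorem~\ref{thm:intro}.

\begin{proposition}\label{prop:examples}
CAT(0) complexes, Hilbert spaces, Hadamard manifolds, complete Euclidean buildings, and Hadamard spaces of dimension at most $2$ are infinitesimally polyhedral. The property passes to finite products and to closed convex subsets.
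\end{proposition}

\begin{proof}
A CAT(0) complex is complete, and its tangent cones are the cones over its links \cite[Chapter I.7]{BH99}. The spaces of directions of a Euclidean building are spherical buildings \cite{KL97}. In both cases the tangent cones are polyhedral. For Hilbert spaces and Hadamard manifolds, finite subsets of tangent cones lie in Euclidean spaces. Tangent cones commute with finite products, and a product of polyhedral cones is the cone over a spherical join, so it is polyhedral. A tangent cone of a closed convex subset embeds isometrically in the ambient tangent cone.

Now let $H$ have dimension at most $2$, and let $\Sigma$ be one of its completed spaces of directions. Then $\Sigma$ is CAT(1), and its compact subsets have dimension at most $1$ by \cite[Theorem A]{Kleiner99}. Given a finite set $F\subset\Sigma$, let $\Lambda$ be the union of $F$ and all geodesics of length less than $\pi$ between points of $F$. Any two of these geodesics meet in a connected set or not at all, so $\Lambda$ is a finite metric graph. After truncation at $\pi$, its path metric agrees on $F$ with the metric of $\Sigma$.

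It remains to see that $\Lambda$ has girth at least $2\pi$, for then the cone over $\Lambda$ is a polyhedral cone containing the cone over $F$ isometrically. An embedded circle of length less than $2\pi$ can be contracted along geodesics to one of its points. So it is null-homotopic in a compact subset of $\Sigma$. This is impossible, since a compact metric space of dimension at most $1$ retracts onto each of its embedded circles \cite[Theorem VI.4]{HW41}.
\end{proof}

\subsection{CAT(0) structures on reduced spaces}

\begin{corollary}\label{cor:arenas}
For every $N$ there is a compact cubical presentation $X^*$ satisfying the uniform $C''(\frac1N)$ condition, with $\widetilde X$ a tree, such that:
\begin{enumerate}
\item no $\pi_1X^*$-invariant metric inducing the topology of $\bar X^*$ is CAT(0), and
\item every isometric action of a finite-index subgroup of $\pi_1X^*$ on a CAT(0) complex has a fixed point, and so is not proper.
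\end{enumerate}
\end{corollary}

\begin{proof}
Take $\gamma>2N$ in Construction~\ref{cons}. By Subsection~\ref{subsec:sc}, $\bar X^*$ is the universal cover of the finite $2$-complex $X^*$. An invariant metric on it is complete, by local compactness and cocompactness. If it were CAT(0), then Theorem~\ref{thm:main} and Proposition~\ref{prop:examples} would give a fixed point for a free action of an infinite group.

An action of a subgroup of index $i$ on a CAT(0) complex $H$ induces an action of $\Gamma$ on $H^i$, which is infinitesimally polyhedral. One coordinate of a $\Gamma$-fixed point is fixed by the subgroup.
\end{proof}

\subsection{Systolic groups}

\begin{corollary}\label{cor:systolic}
For every $k\geq6$ there is an infinite torsion-free hyperbolic group that acts geometrically on a $k$-systolic complex, and that fixes a point in every isometric action on a CAT(0) complex.
\end{corollary}

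\begin{proof}
For $\gamma>2k$, the presentation in Construction~\ref{cons} satisfies the graphical $C(k)$ condition. Osajda and Prytu{\l}a \cite[Theorem F]{OP18} proved that a group acting geometrically on a simply connected $C(k)$ graphical complex acts geometrically on a $k$-systolic complex. Now apply Theorem~\ref{thm:intro}.
\end{proof}

\section{Final comments}\label{sec:final}

\subsection{Shorter pieces?}\label{subsec:sharp}
Suppose that a presentation as in Subsection~\ref{subsec:sc} has pieces of length at most $1$ and relators of girth at least $6$. Make each triangle of $X^*$ equilateral. The link of a cone point is a relator. The link of the vertex of $X$ is the bipartite graph joining each vertex of $\bigsqcup Y_i$ to the letters that leave it. It has no bigons because the relators are immersed, and a $4$-cycle in it would give a piece of length $2$. So all links have girth at least $6$, and $\bar X^*$ is CAT(0). Theorem~\ref{thm:intro} therefore fails for pieces of length $1$.

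\subsection{Beyond polyhedra?}
We have not shown that our groups admit no geometric action on an arbitrary CAT(0) space. Such a space would have dimension at least $3$ and a tangent cone that is not finitely polyhedral.

\begin{prob}
Is there, for every $N$, a finitely presented graphical $C'(\frac1N)$ group that is infinite and fixes a point in every isometric action on a Hadamard space?
\end{prob}

Sections~\ref{sec:sample}--\ref{sec:fixed} use the hypothesis on tangent cones only through the inequality of Theorem~\ref{thm:discrete}. Extending that inequality to all Hadamard cones, with any absolute constant in place of $144$, would therefore give a positive answer.

\end{document}
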